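# Rational cuspidal plane curves of log general type are rigid, but ℚ-acyclic surfaces need not be

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every rational cuspidal plane curve whose complement is of log general type is projectively rigid, as Flenner and Zaidenberg conjectured. This covers all rational cuspidal curves with at least three cusps. We also show that their conjecture for arbitrary ℚ-acyclic surfaces of log general type is false: such a surface can have moduli, and its logarithmic tangent sheaf can have nonzero Euler characteristic. Our examples also disprove Palka's Negativity Conjecture.

## 1. Introduction

We work over ℂ. A smooth surface $S$ is *ℚ-acyclic* if $H_i(S,\mathbb Q)=0$ for $i>0$. The basic example is $\mathbb P^2\setminus C$, where $C$ is *rational cuspidal*, that is, rational with only unibranch singularities.

Let $(X,D)$ be the minimal simple normal crossing (snc) completion of a ℚ-acyclic surface of log general type. For a plane curve we use the minimal log resolution. Put $K=K_X$ and $\mathcal T=T_X(-\log D)$. Then $H^0(\mathcal T)=0$. The following conjectures have guided the subject.

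* **Rigidity Conjecture** (Flenner–Zaidenberg [FZ94], [FZ96, 2.1]). The pair is *rigid*, $H^1(\mathcal T)=0$, and *unobstructed*, $H^2(\mathcal T)=0$.
* **Weak Rigidity Conjecture** (same sources). $\chi(\mathcal T)=0$.
* **Negativity Conjecture** (Palka [Pa, 4.7]). $\kappa(K+\frac12D)=-\infty$.
* **tom Dieck–Petrie Conjecture** (in the form [Pe, 1.1(a)]). Some birational morphism $X\to\mathbb P^2$ maps $D$ onto a union of lines and conics.

**Previous results.** Flenner and Zaidenberg proved their conjecture for curves of degree $d$ with at least three cusps, one of which has multiplicity $d-2$ or $d-3$ [FZ96, FZ00]. Koras and Palka proved that a rational cuspidal curve has at most four cusps, and that only one curve has four [KP].

The best general results on rigidity were conditional. The Negativity Conjecture implies the other three conjectures. Palka and Pełka [PP] deduced rigidity from it for plane curves, and Pełka [Pe] treated all ℚ-acyclic surfaces. Both proofs proceed by classification.

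Our first theorem is unconditional and uses no classification of curves.

**Theorem A.** *Let $C\subset\mathbb P^2$ be a rational cuspidal curve whose complement is of log general type. Then $H^1(X,\mathcal T)=0$. In particular, every small equisingular deformation of $C$ in $\mathbb P^2$ is projectively equivalent to $C$.*

By Wakabayashi [Wa], the hypothesis holds whenever $C$ has at least three cusps.

**Corollary.** *In each degree there are finitely many such curves up to projective equivalence, and each can be defined over a number field. For each of them $h^2(\mathcal T)=K\cdot(K+D)$, so the Rigidity and Weak Rigidity Conjectures are equivalent for plane curves.*

For general ℚ-acyclic surfaces all four conjectures fail.

**Theorem B.**

1. *There is a one-parameter family of smooth affine ℚ-acyclic surfaces of log general type with uncountably many isomorphism classes. Every member has $h^1(\mathcal T)=h^2(\mathcal T)\ge1$.*
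2. *There is a smooth affine ℚ-acyclic surface of log general type with $\chi(\mathcal T)=1$ and $\kappa(K+\frac12D)=2$. No birational morphism $X\to\mathbb P^2$ maps its boundary onto a union of lines and conics.*

We do not decide whether $K\cdot(K+D)=0$ for all curves in Theorem A, so unobstructedness and negativity remain open for plane curves. The surfaces in Theorem B have torsion in $H_1$, so the ℤ-acyclic case also remains open.

**Method.** A multivalued volume form defines a flat connection on $K$, and hence a linear map
$$\nabla:H^2(\mathcal T)^*\to H^0(2K+D)$$
of index $h^1(\mathcal T)$. Its kernel consists of holomorphic 1-forms on a cyclic cover (§3). The $\partial\bar\partial$-lemma gives an odd nonlinear map from the kernel to the cokernel. The Borsuk–Ulam theorem then shows that the index is zero, unless $C$ lies in a special pencil (§4). We exclude this pencil in §5. Section 6 proves Theorem B and is independent of §§3–5.

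Logarithmic connections on line bundles are a standard tool of Esnault and Viehweg [EV]. Such connections and canonical covers were recently used for Wahl's related conjectures on surface singularities [QHD, PS]. Lemma 1 is close to Dimca and Sticlaru's description of Milnor fibre cohomology by divergence-free syzygies, recalled in [Zh, §3].

## 2. Notation and known facts

In §§2–5, $C=\{Q=0\}$ is as in Theorem A. Its degree is $d\ge4$, and $S=\mathbb P^2\setminus C$. The divisor $D=\sum D_i$ is a tree of smooth rational curves, and $D_0$ is the strict transform of $C$. The divisor $D-D_0$ is negative definite, and $e(S)=1$.

Let $v_i$ be the multiplicity of $D_i$ in the total transform of $C$. Let $A_i-1$ be its multiplicity in $K_{X/\mathbb P^2}$.

The *determinant* of a subdivisor of $D$ is the determinant of minus its intersection matrix. A *twig* is a chain of non-branching components that starts at an end of the tree. We use the following facts.

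**(F1)** We have $h^0(\mathcal T)=0$ and $\chi(\mathcal T)=K\cdot(K+D)=h^0(2K+D)$. See [FZ94, Lemma 1.3] and [Pa, Lemma 4.3(i)]. The formula $\chi(\mathcal T)=K\cdot(K+D)$ holds for every ℚ-acyclic surface.

**(F2)** Let $K+D=P+B$ be the Zariski decomposition, with $P$ nef. Then $B$ is the bark of $D$ [Pa, Lemmas 2.1 and 2.4]. Explicitly, let $T=T_1+\dots+T_m$ be a maximal twig, numbered from the end of the tree, and let $(\gamma_{ij})$ be the inverse of minus its intersection matrix. Then $B$ is the sum, over all maximal twigs, of the divisors $\sum_j\gamma_{1j}T_j$.

Put $w_i=P\cdot D_i\ge0$. If $D_i$ is not in a twig, then
$$w_i=D_i\cdot(D-D_i)-2-\sum_T\frac1{\det T},$$
where $T$ runs over the maximal twigs meeting $D_i$. The logarithmic Bogomolov–Miyaoka–Yau inequality [KNS] gives $P^2\le3e(S)=3$.

**(F3)** (Zariski; see [Zh, §3].) If $L$ is a rank one local system of prime order on $S$, then $H^1(S,L)=0$. Hence $\dim H^2(S,L)=e(S)=1$.

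**(F4)** (Deligne [De].) Let $U$ be a smooth surface with an snc completion $\bar U$. The logarithmic 2-forms on $\bar U$ map isomorphically onto $F^2H^2(U,\mathbb C)$. The conjugates of the holomorphic 2-forms on $\bar U$ map isomorphically onto $\mathrm{Gr}_F^0H^2(U,\mathbb C)$.

**(F5)** (Resolution of a branch; see [EN].) An exceptional component of $D$ has at most three neighbours. Those with three are the *rupture curves*, one for each Puiseux pair.

The two branches of $D$ at a rupture curve $H$ that do not contain $D_0$ are its *inner branches*. They consist of the curves created before $H$ over the same cusp. Their determinants $p_H,q_H\ge2$ are coprime, and at least one of them is a twig.

Both are twigs exactly when $H$ is the first rupture curve of its cusp, and then $A_H=p_H+q_H$. If $H$ is the last one, then $v_H=p_Hq_H$, and resolving that cusp lowers the self-intersection of $C$ by $p_Hq_H$.

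## 3. A connection on the canonical bundle

Put
$$V=H^0\big(X,\Omega^1_X(\log D)\otimes K\big),\qquad V'=H^0(X,2K+D).$$
By Serre duality $V=H^2(\mathcal T)^*$. So (F1) gives
$$h^1(\mathcal T)=\dim V-\dim V'.\tag{1}$$

The multivalued 2-form
$$\Omega=Q^{-3/d}\,(x\,dy\wedge dz-y\,dx\wedge dz+z\,dx\wedge dy)$$
has no zeros or poles on $S$. Its order along $D_i$ is $a_i-1$, where
$$a_i=A_i-3v_i/d.$$
In particular $K+D\equiv\sum a_iD_i$.

The form $\Omega$ becomes single-valued on the connected étale cyclic cover $\tilde S\to S$ of degree $n=d/\gcd(d,3)$. The normalization $Y'$ of $X$ in $\tilde S$ has cyclic quotient singularities. Let $Y$ be its minimal resolution and let $E=\sum E_j=Y\setminus\tilde S$, an snc divisor. The Galois group $\mu_n$ acts on $Y$.

Every $\omega\in V$ can be written as $\omega=\beta\otimes\Omega$, where $\beta$ is a regular 1-form on $\tilde S$ and an eigenform for $\mu_n$. Define
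$$\nabla\omega=d\beta\otimes\Omega .$$
Near a point of $D$, write $\Omega=z_1^{k_1}z_2^{k_2}\Omega_0$ and $\omega=\alpha\otimes\Omega_0$, where $\Omega_0$ generates $K$ and only equations of components of $D$ have nonzero exponents. Then
$$\nabla\omega=\Big(d\alpha-\big(k_1\tfrac{dz_1}{z_1}+k_2\tfrac{dz_2}{z_2}\big)\wedge\alpha\Big)\otimes\Omega_0 .$$
This is a section of $\Omega_X^2(\log D)\otimes K$. So $\nabla$ is a linear map $V\to V'$, and (1) becomes
$$h^1(\mathcal T)=\dim\ker\nabla-\dim\operatorname{coker}\nabla.\tag{2}$$

For $\omega\neq0$, let $r_i\in\mathbb Q$ be the order of $\beta$ along $D_i$, as a multivalued section of $\Omega^1_X(\log D)$. Then
$$b_i:=a_i+r_i=1+\operatorname{ord}_{D_i}\omega\quad\text{is a positive integer.}\tag{3}$$
Hence $r_i\equiv3v_i/d \pmod{\mathbb Z}$, and $r_0\ge3/d>0$.

**Lemma 1.** *If $\nabla\omega=0$, then $\beta$ extends to a holomorphic 1-form on $Y$.*

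*Proof.* Assume $\beta\ne0$, and let $\nu_j$ be its order along $E_j$ as a section of $\Omega^1_Y(\log E)$. If $E_j$ dominates $C$, then $\nu_j>0$, because $r_0>0$. The other components of $E$ are contracted by $Y\to\mathbb P^2$, so they form a negative definite divisor.

Near a general point of $E_j=\{z=0\}$, write $\beta=z^{\nu_j}(u\,dz/z+v\,dw)$. Since $d\beta=0$, we have $\nu_jv=\partial u/\partial w$ on $E_j$. So if $\nu_j\ne0$, then $u$ does not vanish identically on $E_j$.

Put $M=\sum\nu_jE_j$ and regard $\beta$ as a section of $\Omega^1_Y(\log E)(-M)$. If $\nu_j\neq0$, its residue is a nonzero section of $\mathcal O_{E_j}(-M)$, so $M\cdot E_j\le0$.

Write $M=M^+-M^-$ with $M^\pm$ effective and without common components. Then $M\cdot M^-\le0$, so $(M^-)^2\ge M^+\cdot M^-\ge0$. Negative definiteness gives $M^-=0$.

Thus $\beta$ is logarithmic. Its residues are constants with $\sum\operatorname{res}_{E_j}(\beta)[E_j]=0$ in $H^2(Y,\mathbb C)$. They vanish on the components dominating $C$. By negative definiteness they all vanish. ∎

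## 4. An odd map from the kernel to the cokernel

Let $\omega=\beta\otimes\Omega\in\ker\nabla$. By Lemma 1, $\Theta=i\beta\wedge\bar\beta$ is a smooth closed real $(1,1)$-form on $Y$. It is $\mu_n$-invariant, so its class on $\tilde S$ lies in $H^2(S,\mathbb R)=0$. Hence
$$[\Theta]=-2\pi\sum_j\theta_j[E_j]\quad\text{in }H^2(Y,\mathbb R)$$
for some real numbers $\theta_j$.

Choose Hermitian metrics on the bundles $\mathcal O(E_j)$, with canonical sections $s_j$. By the $\partial\bar\partial$-lemma there is a real function $\psi$ on $\tilde S$ such that
$$\bar\partial\partial\psi=\bar\beta\wedge\beta,\qquad\psi-\sum_j\theta_j\log|s_j|^2\in C^\infty(Y).$$
After averaging, we may assume that $\psi$ is $\mu_n$-invariant. As $\omega$ varies, the forms $\Theta$ span a finite-dimensional real vector space. Making our choices on a basis, we may also assume that $\psi$ depends linearly on $\Theta$.

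Define
$$\tau(\omega)=\beta\wedge\partial\psi,\qquad\sigma(\omega)=\tau(\omega)\otimes\Omega=\omega\wedge\partial\psi .$$

**Lemma 2.** *We have $\sigma(\omega)\in V'$. If $\sigma(\omega)\in\nabla V$, then $\tau(\omega)=0$.*

*Proof.* The form $\partial\psi$ is a smooth section of $\Omega^1_Y(\log E)$, and $\bar\partial\tau=-\beta\wedge\bar\beta\wedge\beta=0$. So $\tau$ is a holomorphic section of $\Omega^2_Y(\log E)$.

By invariance, $\sigma(\omega)$ is a holomorphic section of $2K$ on $S$. Over a general point of $D_i$, the map $Y\to X$ has the form $(z,w)\mapsto(z^m,w)$. So $\partial\psi$ is a bounded section of $\Omega^1_X(\log D)$ there, and $\sigma(\omega)$ is a bounded section of $2K+D$. It extends to $X$ by the theorems of Riemann and Hartogs.

If $\sigma(\omega)=\nabla(\beta'\otimes\Omega)$, then $\tau=d\beta'$ is exact on $\tilde S$. By (F4), $\tau=0$. ∎

**Proposition 3.** *If $\omega\in\ker\nabla$ is nonzero, then $\tau(\omega)\ne0$.*

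We prove this in §5.

**Proof of Theorem A.** The map $\omega\mapsto[\sigma(\omega)]\in\operatorname{coker}\nabla$ is continuous. It is odd, because $\omega$ and $-\omega$ have the same $\Theta$. By Lemma 2 and Proposition 3, it has no zero on the unit sphere of $\ker\nabla$. The Borsuk–Ulam theorem gives $\dim\operatorname{coker}\nabla\ge\dim\ker\nabla$. By (2), $h^1(\mathcal T)=0$.

Every small deformation of $(X,D)$ is therefore trivial. Blowing down gives the statement about $C$, as in [FZ96, 2.1]. ∎

**Proof of the Corollary.** The rational cuspidal curves of degree $d$ form a constructible set. Partition it into finitely many smooth irreducible strata over which the minimal log resolutions form families. If a curve as in Theorem A lies in a stratum, then its $\mathrm{PGL}_3$-orbit contains a Zariski open subset of that stratum. So there are finitely many such orbits.

The automorphisms of ℂ permute these orbits. Hence each orbit is defined over $\bar{\mathbb Q}$ and has a $\bar{\mathbb Q}$-point. The formula for $h^2$ follows from (F1). ∎

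## 5. Proof of Proposition 3

Suppose that $\omega\ne0$, $\nabla\omega=0$ and $\beta\wedge\partial\psi=0$. We derive a contradiction in four steps.

### Step 1. A fibration with a fibre contained in $D$

Let $\varphi$ be a local primitive of $\beta$ on $Y$. The form $\partial\psi-\bar\varphi\beta$ is closed and of type $(1,0)$, so it is a local holomorphic section of $\Omega^1_Y(\log E)$. Its product with $\beta$ is zero. So it equals $u\beta$ for a local meromorphic function $u$, and $du\wedge\beta=0$.

Changing $\varphi$ changes $u$ by a constant. Hence $du=\xi\beta$ for a global rational function $\xi$ on $Y$, and $d\xi\wedge\beta=0$.

If $\theta_j\ne0$, then $u$ has a pole along $E_j$, and so does $\xi$. Such a $j$ exists because $[\Theta]\ne0$. Thus $\xi$ is not constant, and $\beta$ vanishes on its fibres. It follows that $\beta$ is the pullback of a holomorphic form on the base curve $\Sigma$ of the Stein factorization of $\xi$.

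Since $\Sigma$ has positive genus, $Y\dashrightarrow\Sigma$ is a morphism, and it factors through $Y'$. The group $\mu_n$ permutes its fibres, because $\beta$ is an eigenform. Taking quotients, we obtain a morphism with connected fibres
$$f:X\to\Sigma/\mu_n\cong\mathbb P^1 .$$
Write $F_c=f^*(c)$, and let $F$ be a general fibre, of genus $g$.

The class $[\Theta]$ is a positive multiple of the fibre class of $Y\to\Sigma$. Every $E_j$ with $\theta_j\ne0$ is vertical, being a pole of $\xi$. Pushing forward, we see that $F$ is numerically a real combination of vertical components of $D$.

By Zariski's lemma on fibres, $D$ contains the support of a whole fibre. This fibre contains $D_0$, because $D-D_0$ is negative definite. We take it to be $F_\infty$.

We have $\beta=f^*\beta_0$ for a multivalued form $\beta_0$ on $\mathbb P^1$. Say that a multivalued form on a curve has *exponent* $\rho$ at a point if it is locally a unit times $z^{\rho-1}dz$. On $\mathbb P^1$ the exponents satisfy
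$$\sum(1-\rho)=2.\tag{4}$$
The exponents $\rho_c$ of $\beta_0$ are positive, since $\beta_0$ is holomorphic on $\Sigma$.

If $D_i$ has multiplicity $m_i$ in $F_c$, then $r_i=\rho_cm_i$. If $D_i$ is horizontal, then $r_i=0$.

### Step 2. The horizontal components

Let $H\subset D$ be horizontal. By (3), $a_H$ is a positive integer and $3v_H/d\in\mathbb Z$.

The form $\beta|_H=(f|_H)^*\beta_0$ has positive exponents. They are integers away from the nodes of $D$, since $\beta$ is locally single-valued there. At most three nodes lie on $H$. By (4), there are exactly three, their exponents add up to $1$, and all other exponents equal $1$. In particular, $H$ is a rupture curve.

Let $R$ be an inner branch at $H$. The divisor $\sum v_iD_i$ is orthogonal to the components of $R$. By Cramer's rule, $v_j\det R\in v_H\mathbb Z$ for $D_j\subset R$. The exponent at a node $H\cap D_j$ is congruent to $3v_j/d$ modulo ℤ. So the exponents $\varepsilon,\varepsilon'\in(0,1)$ at the two inner nodes have denominators dividing $p_H$ and $q_H$. These denominators are coprime, so $\varepsilon\ne\varepsilon'$.

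Since $D$ is a tree, $H$ meets $F_\infty$ only at its third node. So $f|_H$ is a polynomial, say of degree $e$. We claim that $e=1$.

At a point of ramification index $k$ over $c$, the exponent of $\beta|_H$ is $k\rho_c$. Hence all $\rho_c\le1$. By (4), there are two finite values $c_1,c_2$ with $\rho_{c_j}<1$. Any unramified point of $H$ over them is an inner node.

By Riemann–Hurwitz, $c_1$ and $c_2$ together have at least $e+1$ preimages in $H$. If $k_0\le2$ of these are unramified, there are at most $k_0+(2e-k_0)/2$ preimages. So $k_0=2$, and all other preimages have index $2$.

Thus both inner nodes are unramified. As $\varepsilon\ne\varepsilon'$, one lies over $c_1$ and the other over $c_2$. If $e>1$, then each $c_j$ also has a preimage of index $2$, which gives $\varepsilon=\varepsilon'=\frac12$. This is impossible, so $e=1$.

Therefore $H$ is a section, and $\beta_0$ has exactly three exponents different from $1$:
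$$\rho_1:=\rho_{c_1},\qquad\rho_2:=\rho_{c_2},\qquad\rho_\infty=1-\rho_1-\rho_2 .$$

Every horizontal component meets $F_\infty$, so none lies in an inner branch of another. Hence there is at most one over each cusp. Call a cusp a *base cusp* if it carries a horizontal component, and *free* otherwise. Let $t\ge1$ be the number of base cusps.

The components of $F_\infty$ other than $D_0$ are the curves over the free cusps and the curves created after the horizontal ones. Contract them, and let $C_1$ be the image of $D_0$ on the resulting smooth surface. Since each $H$ is a section, $C_1$ is a reduced fibre and $C_1\cdot H=1$. By minimality of the resolution, each $H$ is the last curve over its cusp.

We record four consequences.

**(a)** We have $\sum_Hp_Hq_H=d^2$, because $C_1^2=0$.

**(b)** The genus $g=p_a(C_1)$ is the sum of the $\delta$-invariants of the free cusps. Moreover $g\ge1$. Indeed, $\omega|_F$ is a nonzero section of $N_F^*\otimes K|_F\cong K_F$.

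**(c)** We have $\rho_\infty=r_0=3/d$, since $r_0\equiv3/d$ modulo ℤ and both lie in $(0,1)$. The denominator of $3/d=1-\rho_1-\rho_2$ is a product of two coprime integers greater than $1$. Hence $d\ge10$. Also $b_0=1$, and $b_i=A_i$ for the curves over a free cusp, because $m_i=v_i$ for them.

**(d)** For $j=1,2$, the components of $D$ in $F_{c_j}$ form exactly $t$ connected divisors, namely one inner branch for each $H$.

### Step 3. We have $g=1$ and $t\le2$

Let $\mathcal O(N)\subset\Omega^1_X(\log D)$ be the saturated invertible subsheaf defined by $df$. Computing with $\beta$ gives
$$N\equiv\sum r_iD_i+(\text{an effective divisor}).$$

Let $\Delta\subset\mathbb P^1$ be a finite set containing $c_1,c_2,\infty$ and all critical values of $f$. Let $Z$ be the reduced sum of the components of the fibres over $\Delta$ that are not in $D$. Computing with $df$ gives
$$N\equiv(|\Delta|-2)F-Z .$$
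Since $c_2(\Omega^1_X(\log D))=e(S)=1$ and the subsheaf is saturated,
$$1\ge N\cdot(K+D-N)=N\cdot P-Z\cdot B-Z^2 .\tag{5}$$
Here we used that all twigs are vertical.

We claim that $Z^2+Z\cdot B\le0$. For a maximal twig $T$ as in (F2), put $z_j=Z\cdot T_j\in\mathbb Z_{\ge0}$. Let $Z'$ be the sum over all maximal twigs of $\sum_{i,j}\gamma_{ij}z_iT_j$. For $i\le j$ we have
$$\gamma_{ij}=\frac{\det(T_1+\dots+T_{i-1})\,\det(T_{j+1}+\dots+T_m)}{\det T}>0 .$$
So $\gamma_{jj}\ge\gamma_{1j}$, and therefore $Z\cdot Z'\ge Z\cdot B$. The divisor $Z+Z'$ is vertical and orthogonal to the twigs. Hence
$$0\ge(Z+Z')^2=Z^2+Z\cdot Z'\ge Z^2+Z\cdot B,$$
as claimed.

Now (5) and the nefness of $P$ give $\sum r_iw_i\le N\cdot P\le1$. By (F2),
$$3\ge P^2=\sum a_iw_i\ge\sum b_iw_i-1 .$$

By (b) there is a free cusp, so $C$ has at least two cusps, and $w_0$ is the number of cusps minus $2$. For a cusp $x$ put
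$$\lambda(x)=1+\sum b_iw_i ,$$
where the sum runs over the rupture curves over $x$. Our inequality yields
$$\sum_x\lambda(x)\le6.\tag{6}$$

A first rupture curve with determinants $p,q$ has $w=1-\frac1p-\frac1q\ge\frac16$. Every later rupture curve has $w\ge\frac12$.

*Free cusps.* Here $b_i=A_i$.

* An ordinary cusp has $\lambda=1+\frac56=\frac{11}6$.
* Any other cusp with one Puiseux pair has $\lambda\ge1+7\cdot\frac3{10}=\frac{31}{10}$.
* A cusp with several pairs has $\lambda\ge1+5\cdot\frac12$.

So the free cusps contribute at least $\frac{11}6$ to (6). They contribute at least $\frac{31}{10}$ if $g\ge2$.

*Base cusps.* Here $\lambda\ge1+a_Hw_H$, and we claim that $a_Hw_H\ge\frac12$. This is clear unless $H$ is a first rupture curve and $a_H\le2$. In that case $a_H=p+q-3pq/d$, so by (c)
$$w_H=1-\frac3d-\frac{a_H}{pq}\ge\frac7{10}-\frac{a_H}6 .$$
This gives the claim for $a_H=1$ and for $a_H=2$. So each base cusp contributes at least $\frac32$.

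We can now exclude three cases.

* If $t\ge3$, the sum in (6) is at least $\frac92+\frac{11}6>6$.
* If $t=2$ and $g\ge2$, it is at least $3+\frac{31}{10}>6$.
* If $t=1$ and $g\ge2$, then $a_H=(K+D)\cdot F=2g-1\ge3$. By (a), $p_H$ and $q_H$ are coprime squares, so $w_H\ge1-\frac14-\frac19=\frac{23}{36}$. The sum is at least $1+\frac{23}{12}+\frac{31}{10}=\frac{361}{60}>6$.

Hence $g=1$ and $t\le2$.

### Step 4. The elliptic case

Let $X\to X_0$ be the relatively minimal model of $f$, with fibres $\Phi_c$. It is a rational elliptic surface with a section, so $K_{X_0}\sim-\Phi_\infty$. By (b), the fibre $\Phi_\infty\cong C_1$ has Kodaira type II.

After scaling $\omega$, we have
$$\omega=\frac{df}{(f-c_1)(f-c_2)}\otimes\eta,\qquad\eta=(f-c_1)^{\rho_1}(f-c_2)^{\rho_2}\,\Omega .$$
So $\eta$ is a single-valued rational 2-form. Its order along $D_i$ is $b_i-1$ if $D_i\not\subset F_\infty$, and $b_i-1-m_i$ otherwise. Hence $\eta\in H^0(K+F_\infty)$, and its divisor on $X_0$ is exactly $-\Phi_\infty$.

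On the other hand, $\eta$ vanishes along every component of $F_{c_j}$ that meets $S$. Therefore the strict transforms of all components of $\Phi_{c_1}$ and $\Phi_{c_2}$ lie in $D$.

Since $e(X_0)=12$ and $e(\Phi_\infty)=2$, we may assume that $e(\Phi_{c_1})\le5$. Then $\Phi_{c_1}$ has type $\mathrm I_k$, II, III or IV. The log canonical thresholds of these fibres are $1,\frac56,\frac34,\frac23$ respectively.

Let $\ell$ be a prime dividing the denominator of $\rho_1$. The function $\eta/\Omega$ is locally single-valued on $S$, so $\ell$ divides the order of $f-c_1$ along every curve in $S$. Also, $f$ has a simple pole along $D_0$. So $(f-c_1)^{1/\ell}$ defines a connected étale cyclic cover $U\to S$ of degree $\ell$. By (F3), every nontrivial eigenspace of $H^2(U,\mathbb C)$ has dimension $1$.

Put $s=\lfloor\ell/2\rfloor/\ell\in[\frac13,\frac12]$, and consider the rational 2-forms
$$\eta'=(f-c_1)^{-s}\eta,\qquad\eta''=(f-c_1)^{s-1}\eta$$
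on $U$. As multivalued forms on $X_0$, they have divisors
$$-s\Phi_{c_1}-(1-s)\Phi_\infty\qquad\text{and}\qquad-(1-s)\Phi_{c_1}-s\Phi_\infty .$$

The first polar divisor is Kawamata log terminal. So $\eta'$ is square integrable, and it is holomorphic on an snc completion $\bar U$. The same holds for $\eta''$, unless $\ell=3$ and $\Phi_{c_1}$ has type IV.

In that remaining case the polar divisor of $\eta''$ is log canonical. The only divisor with log discrepancy zero is the exceptional curve $G$ of the blow-up of the triple point of $\Phi_{c_1}$. The three components through this point have strict transforms in the snc divisor $D$, so $G$ appears on $X$.

The curve $G$ separates these three components in $F_{c_1}$. By (d) and $t\le2$, it must lie in $D$. So in this case too $\eta''$ is regular on $U$, with at most logarithmic poles on $\bar U$.

The forms $\overline{\eta'}$ and $\eta''$ have the same nontrivial character. By (F4), their classes in $H^2(U,\mathbb C)$ are linearly independent. This contradicts (F3), and completes the proofs of Proposition 3 and Theorem A. ∎

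## 6. Proof of Theorem B

**Lemma 4.** *Let $X$ be a smooth projective rational surface. Let $D$ be an snc tree of rational curves whose components form a basis of $H^2(X,\mathbb Q)$. Then $S=X\setminus D$ is ℚ-acyclic and affine. If $2K+D$ is numerically equivalent to an effective ℚ-divisor, then $S$ is of log general type.*

*Proof.* The restriction $H^i(X,\mathbb Q)\to H^i(D,\mathbb Q)$ is bijective for $i\le3$. So $H_i(S,\mathbb Q)=H^{4-i}(X,D;\mathbb Q)=0$ for $i>0$. Smooth ℚ-acyclic surfaces are affine by Fujita [Fu, 2.5].

Some combination of the components of $D$ is ample, so $D$ is big. Under the last hypothesis, $2(K+D)=(2K+D)+D$ is therefore big. ∎

Both examples use the device of tom Dieck and Petrie [tDP]: blow up a node on a cycle of curves, and leave the exceptional curve out of the boundary.

### 6.1. A family with moduli

Let $J$ be an elliptic curve and let $\epsilon\in J$ be a point of order $2$. Let $\Gamma\cong(\mathbb Z/2)^2$ act on $J\times\mathbb P^1$ through the involutions
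$$\iota_1(z,u)=(-z,-u),\qquad\iota_2(z,u)=(\epsilon-z,-1/u).$$
Each $\iota_j$ has eight isolated fixed points, and $\iota_1\iota_2$ has none. So the quotient has eight $A_1$ singularities. Let $X_0$ be its minimal resolution.

The surface $X_0$ is ruled over $J/\Gamma\cong\mathbb P^1$, so it is rational. Its Euler number is $(0-16)/4+8\cdot2=12$, so $b_2(X_0)=10$.

The second projection induces an elliptic fibration $X_0\to\mathbb P^1/\Gamma$, with fibre class $\Phi$. The quotient map is étale in codimension one and the resolution is crepant. Hence $K_{X_0}\equiv-\frac12\Phi$.

The fibres over the orbits $\{0,\infty\}$ and $\{\pm i\}$ have type $\mathrm I_0^*$:
$$\Phi_1=2M_1+T_1+\dots+T_4,\qquad\Phi_2=2M_2+T_5+\dots+T_8 .$$
Here $M_j=J/\iota_j$, and the $T_k$ are the exceptional curves.

Let $H\subset X_0$ be the strict transform of the image of $\{0\}\times\mathbb P^1$. It is a smooth rational curve with $H\cdot\Phi=2$, so $H^2=-1$.

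The fixed points $(0,0)$ and $(0,\infty)$ lie in different orbits. So $H$ meets $\Phi_1$ transversally on two different exceptional curves, say $T_1$ and $T_2$. The points $(0,\pm i)$ lie in one free orbit. So $H$ meets $\Phi_2$ at a single point, where it is transversal to $M_2$.

Thus $D'=H+M_1+M_2+\sum T_k$ is a connected snc divisor with eleven rational components. Its only cycle is $H,T_1,M_1,T_2$.

Let $\pi:X\to X_0$ be the blow-up of $H\cap T_1$, with exceptional curve $L$. Let $D$ be the strict transform of $D'$. Then $D$ is a tree with $11=b_2(X)$ components.

These components are independent. Indeed, push a numerical relation among them forward to $X_0$. Intersecting with $\Phi$ shows that $H$ does not occur in it. By Zariski's lemma, the relation is a multiple of $\Phi_1-\Phi_2$. Intersecting the original relation with $L$ shows that the coefficient of $T_1$ is zero. So the relation is trivial.

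Finally,
$$2K+D=\pi^*(2K_{X_0}+D')\equiv\pi^*\big(D'-\tfrac12\Phi_1-\tfrac12\Phi_2\big)=\pi^*\Big(H+\tfrac12\sum T_k\Big).$$
By Lemma 4, $S_{J,\epsilon}=X\setminus D$ is an affine ℚ-acyclic surface of log general type.

All components of $D$ are $(-2)$-curves, except that $T_1^2=-3$. So $(X,D)$ is a minimal completion, and
$$\chi(\mathcal T)=K^2+K\cdot D=-1+1=0 .$$

A surface of log general type has a unique minimal snc completion [Pe, Lemma 2.1]. In $D$, the curve $M_2$ is the only component with five neighbours. Exactly four of these neighbours are ends of the tree. They meet $M_2$ in the four branch points of the double cover $J\to M_2$. Hence the surface $S_{J,\epsilon}$ determines $J$ up to isomorphism.

The construction works over the Legendre family of elliptic curves with a point of order $2$. The resulting family has uncountably many isomorphism classes and is not locally trivial near any member. So every member has $h^1(\mathcal T)\ge1$. Since $h^0(\mathcal T)=\chi(\mathcal T)=0$, also $h^2(\mathcal T)=h^1(\mathcal T)$. This proves part 1.

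### 6.2. A surface with $\chi(\mathcal T)=1$

Let $X_0$ be the relatively minimal rational elliptic surface
$$y^2=x^3-3x+u$$
over the $u$-line, with fibre class $\Phi$ and zero section $O$. Its singular fibres are two nodal cubics, at $u=\pm2$, and a fibre of type $\mathrm{II}^*$ at $u=\infty$. Let $T$ be the reduced fibre at infinity. The section $O$ and the nine components of $T$ form a basis of $H^2(X_0,\mathbb Q)$.

Let $X\to X_0$ be the blow-up of the two nodes, with exceptional curves $L_\pm$. The strict transforms $R_\pm\sim\Phi-2L_\pm$ of the nodal fibres are smooth rational $(-4)$-curves. Put
$$D=O+T+R_++R_- .$$
This is an snc tree whose twelve components form a basis of $H^2(X,\mathbb Q)$. Its only $(-1)$-curve is $O$, which has three neighbours, so the completion is minimal.

Since $K\sim-\Phi+L_++L_-$, we have
$$2K+R_++R_-\sim0,\qquad2K+D\sim O+T .\tag{7}$$
By Lemma 4, $X\setminus D$ is an affine ℚ-acyclic surface of log general type.

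The nef and big class $O+2\Phi$ is represented by an effective divisor supported on $O+T$. So $O+T$ is big, and $\kappa(K+\frac12D)=2$. Moreover,
$$\chi(\mathcal T)=K^2+K\cdot O+K\cdot T+K\cdot(R_++R_-)=-2-1+0+4=1 .$$

By (7), any birational morphism $X\to\mathbb P^2$ maps $R_++R_-$ to a sextic with at most two components. One of these has degree at least $3$. This proves part 2. ∎
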